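\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem*{Remarks}{Remarks}

\def\al{\alpha}
\def\ga{\gamma}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\dd{\textup{d}}
\def\ii{\textup{i}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\Qb{\overline{\mathbb Q}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\pp{\mathfrak p}
\def\Tr{\operatorname{Tr}}
\def\Gal{\operatorname{Gal}}
\def\SL{\operatorname{SL}}

\begin{document}

\title[Modularity of integral mirror maps]{On the modularity of mirror maps with integral Taylor coefficients}
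\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the integrality theorems for mirror maps. Let $n\ge2$, and let $z_1,\dots,z_n$ be power series in $q_1,\dots,q_n$ with integer coefficients and non-zero Jacobian. Suppose that, for some algebraic numbers $\al_i$ which are linearly independent over $\Q$, the equation $\sum\al_i\,\dd q_i/q_i=0$ is an algebraic differential equation in the variables $z_j$. We show that the $z_j$ are then algebraic functions either of the $q_i$ or of Hilbert modular functions. No linear differential equation, no convergence and no geometric origin is assumed. In particular, an integral two-parameter mirror map whose Yukawa coupling is an anisotropic quadratic form is algebraic or modular. We also obtain a structure theorem when integrality is only known at infinitely many suitable primes.
\end{abstract}

\maketitle

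\section{Introduction and statement of results}

\subsection{Mirror maps}
Let $F(z)=1+\cO(z)$ and $G(z)+\log(z)F(z)$, with $G(0)=0$, be solutions of a linear differential equation with maximal unipotent monodromy at the origin. The series $q(z)=z\exp(G(z)/F(z))$ is the {\em canonical coordinate} of the equation, and the inverse series $z(q)$ is its {\em mirror map}. If the equation governs the periods of a family of elliptic curves over $\Q$, then $z(q)$ is an algebraic function of the modular invariant, so that only finitely many primes occur in its denominators. This integrality survives far beyond the modular case. After work of Dwork \cite{dwork}, Lian and Yau \cite{lianyau} and Zudilin \cite{zud}, Krattenthaler and Rivoal \cite{KR} proved it for all hypergeometric equations of this kind for which the coefficients of $F$ are quotients of factorials. Their theorem has been extended in several directions \cite{delaygue,DRR,KR2}, and there are general results for families of Calabi--Yau varieties \cite{BV,volog}.

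In all these works, a hypergeometric or geometric construction is given and integrality is deduced. In practice, the implication is often used the other way round. The tables \cite{aesz} and Zagier's search \cite{zagier} take integrality as evidence that an equation comes from geometry and, in order two, that it is modular. That this is legitimate is a variant of the Bombieri--Dwork conjecture (see \cite{andre}), about which little is known. The arithmetic criteria of \cite{andre2,bost,CDT,chud} show that a series is algebraic or holonomic provided that it continues analytically to a large enough domain. They do not produce a family of varieties.

We prove such a converse for a class of mirror maps in two or more variables, and we do not even need a linear differential equation. To explain the hypothesis, consider a two-parameter family of K3 surfaces with canonical coordinates $q_1,q_2$. Its Yukawa coupling gives an identity
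\begin{equation}\label{eq:yukawa}
P\left(\frac{\dd q_1}{q_1},\frac{\dd q_2}{q_2}\right)=\Phi\cdot\sum_{j,k=1}^2R_{jk}(z_1,z_2)\,\dd z_j\,\dd z_k,
\end{equation}
where $P$ is a quadratic form over $\Q$, the $R_{jk}$ are rational functions, and $\Phi$ is a series. Suppose that we know only \eqref{eq:yukawa}, and nothing about $\Phi$. For $P(X,Y)=XY$, this says very little, since every pair of series $q_1(z_1)$, $q_2(z_2)$ qualifies. If $P$ does not factor over $\Q$, there is still a large supply of solutions with rational coefficients (see Section~\ref{sec:converse}). We shall see that the {\em integral\/} ones are algebraic or modular.

\subsection{The modularity theorem}
Let $n\ge2$ and $q=(q_1,\dots,q_n)$. We call $z=(z_1,\dots,z_n)\in\Q[[q]]^n$ {\em non-degenerate} if $\det(\partial z_j/\partial q_i)\ne0$. For a non-zero vector $\al\in\Qb^{\,n}$, we can then write
\begin{equation}\label{eq:omega}
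\om_\al:=\sum_{i=1}^n\al_i\frac{\dd q_i}{q_i}=\sum_{j=1}^nw_j\,\dd z_j,
\end{equation}
where the $w_j$ are quotients of power series. We say that $\al$ is {\em admissible} for $z$ if the point $(w_1:\dots:w_n)$ is algebraic over $\Q(z)$. In other words, the foliation $\om_\al=0$ is algebraic in the coordinates $z$. For example, for $n=2$ and $\vartheta=q_1\frac{\partial}{\partial q_1}+\sqrt2\,q_2\frac{\partial}{\partial q_2}$, the vector $(\sqrt2,-1)$ is admissible if and only if $z_1$, $z_2$ and $\vartheta z_1/\vartheta z_2$ satisfy a polynomial relation.

Throughout, $K$ is the number field generated by the ratios of the $\al_i$. We call $\al$ {\em irrational\/} if $K\ne\Q$. We write $V$ for the smallest subspace of $\Q^n$ with $\al\in V\otimes\Qb$. Its dimension $r$ equals $\dim_\Q\sum_i\Q\al_i$, and $r\ge2$ if $\al$ is irrational.

Suppose that $K$ is totally real, and let $\HH$ be the upper half-plane. A {\em Hilbert modular function} for $K$ is a quotient of two Hilbert modular forms of the same parallel weight for a congruence subgroup of $\SL_2(K)$. It depends on variables $\tau_\si\in\HH$ indexed by the embeddings $\si:K\to\R$. Given $\mu\in K^n$ and $c\in(\C^\times)^n$, we consider the substitution
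\begin{equation}\label{eq:subst}
\tau_\si=\frac1{2\pi\ii}\sum_{i=1}^n\si(\mu_i)\log(c_iq_i),
\qquad\text{that is,}\qquad
e^{2\pi\ii\Tr(\nu\tau)}=\prod_{i=1}^n(c_iq_i)^{\Tr(\nu\mu_i)}.
\end{equation}
Here is our main result.

\begin{theo}\label{thm:1}
Let $N\ge1$, let $z\in\Z[1/N][[q]]^n$ be non-degenerate, and let $\al$ be irrational and admissible for $z$. Then one of the following holds.
\begin{enumerate}
\item[(a)] The monomials $q^m$, $m\in V\cap\Z^n$, are algebraic over $\Q(z)$.
\item[(b)] The field $K$ is totally real of degree $r$. There are $\mu\in K^n$ proportional to $\al$ and $c\in(\C^\times)^n$ such that \eqref{eq:subst} makes all Hilbert modular functions for $K$ algebraic over $\C(z)$.\footnote{The substitution is made in Fourier expansions. The result lies in the field of series $\cR$ of Section~\ref{sec:out1}, which also contains the $z_j$. If $r=n$, the assertion can be read as one about holomorphic functions on an open subset of $\HH^n$.}
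\end{enumerate}
In particular, if $\al_1,\dots,\al_n$ are linearly independent over $\Q$, then the series $z_j$ converge, and they are algebraic either over $\Q(q)$ or over the field of Hilbert modular functions for $K$.
\end{theo}

If $P$ is irreducible over $\Q$, the left-hand side of \eqref{eq:yukawa} is a constant times $\om_\al\om_{\al'}$ for two conjugate irrational vectors $\al,\al'$. By \eqref{eq:yukawa}, the point $(w_1:w_2)$ satisfies a quadratic equation over $\Q(z)$. We obtain the following.

\begin{coro}\label{coro:1}
Let $q_i=z_i(1+\cdots)\in z_i\Z[1/N][[z_1,z_2]]$, $i=1,2$, satisfy \eqref{eq:yukawa} with $R_{jk}\in\Q(z_1,z_2)$ and with $P$ irreducible over $\Q$. Then either $q_1$ and $q_2$ are algebraic functions, or $P$ is indefinite and $z_1(q)$, $z_2(q)$ are algebraic over the field of Hilbert modular functions for the splitting field of $P$.
\end{coro}

\begin{Remarks}
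(a) For $r=n$, the two conclusions in turn imply that $\al$ is admissible, and the second one occurs for every totally real field of degree $n$; see Section~\ref{sec:converse}. In this case, Theorem~\ref{thm:1} is therefore a classification.

\smallskip
(b) In case (b), $\tau$ is the period point of a family of abelian varieties with real multiplication, which depends algebraically on $z$. Thus the Picard--Fuchs system, its geometric origin and the arithmeticity of its monodromy group are all consequences of integrality.

\smallskip
(c) If $r<n$, the conjugates of $\om_\al$ define an algebraic foliation of codimension $r$, which is closed under $p$-th powers modulo almost all primes $p$. By Theorem~\ref{thm:1}, its leaves are algebraic, as the conjecture of Ekedahl, Shepherd-Barron and Taylor \cite{ESBT} predicts.
\end{Remarks}

\subsection{The primes in the denominators}
A large part of the conclusion needs much less than integrality at almost all primes.

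\begin{theo}\label{thm:2}
Let $z\in\Q[[q]]^n$ be non-degenerate, and let $\al$ be irrational and admissible for $z$. Suppose that $z\in\Z_{(p)}[[q]]^n$ for infinitely many primes $p$ which do not split completely in $K$. Then one of the following holds.
\begin{enumerate}
\item[(a)] The coefficients $w_j$ in \eqref{eq:omega} are algebraic over $\Q(z)$.
\item[(b)] There are a totally real field $E$ and an embedding $\iota:E\to\R$ with $K\subseteq\iota(E)$, such that a non-zero constant multiple of $\om_\al$ is the pull-back of $\dd\tau_\iota$ under a map, algebraic in $z$, to a Hilbert modular variety for $E$.
\end{enumerate}
\end{theo}

\begin{coro}\label{coro:2}
Let $z\in\Q[[q]]^n$ be non-degenerate and let $\al$ be admissible for $z$. Suppose that $K$ is not totally real and that some $w_j$ is transcendental over $\Q(z)$. Then every sufficiently large prime which does not split completely in $K$ divides the denominator of a Taylor coefficient of $z$.
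\end{coro}

\subsection{Method of proof}
In Dwork's approach to integrality, one starts from a Frobenius structure and shows that it acts by $q\mapsto q^p$. We go in the opposite direction, and we use only what is visible modulo $p$: if $z$ can be reduced modulo $p$, then the forms $\dd q_i/q_i$ are fixed by the Cartier operator. This operator therefore permutes the Galois conjugates of $\om_\al$, each of which defines an algebraic foliation. When the permutation moves $\om_\al$, we construct from it global sections modulo $p$ which behave like partial Hasse invariants. Their existence for infinitely many $p$ shows that the logarithmic conormal bundle of the foliation is pseudo-effective in characteristic zero. This is Lemma~\ref{lem:psef}, the key new step.

Foliations with this positivity property were classified by Touzet \cite{touzet}, with the help of the work of Corlette and Simpson \cite{CS}. His theorem is the deepest result that we quote. It supplies a map to a quotient of a polydisc, about whose dimension and field nothing is known at first. We show that the origin is sent to a cusp. We then use integrality a second time, now at almost all primes, to identify the $q_i$ with the Fourier variables at this cusp.

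\subsection{Related work and perspectives}
Doran \cite{doran} characterised the modular mirror maps among those which are known to come from families of elliptic curves or K3 surfaces. Calegari, Dimitrov and Tang \cite{CDT} showed that integrality singles out the congruence modular forms among those which are known to be modular for a subgroup of finite index of $\SL_2(\Z)$. In Theorem~\ref{thm:1}, neither a family nor a group is given.

Several of the ideas that we use in characteristic $p$ have precedents. A foliation of codimension one which is not closed under $p$-th powers is defined by a closed rational form \cite{CLLPT}, and Mendson and Pereira \cite{MP} study the effect of the Cartier operator on this form, under the name of Cartier transform. Loray, Pereira and Touzet \cite{LPT} use reduction modulo $p$ to obtain numerical information on foliations with trivial canonical class. The reductions of the Hilbert modular foliations appear in \cite{ESBT}, and Goren and de~Shalit \cite{GdS} relate their $p$-curvature to the partial Hasse invariants. Lemma~\ref{lem:psef} can be seen as reversing this relation.

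We do not settle the one-variable problem, namely whether a second order equation with an integral mirror map is modular. Nor do we treat Yukawa couplings with instanton corrections. Our argument needs an irrational admissible vector, and these situations do not offer one. It would be interesting to replace $\om_\al$ by an irrational system of such forms. This seems to require an analogue of Touzet's theorem in higher codimension.

\subsection{Structure of the paper}
Sections~\ref{sec:out1} and~\ref{sec:out2} deduce Theorems~\ref{thm:1} and~\ref{thm:2} from five lemmas. The results quoted from the literature are collected in Section~\ref{sec:tools}, and Section~\ref{sec:aux} contains auxiliary facts about power series. The five lemmas are proved in Sections~\ref{sec:psef}--\ref{sec:affine}. Section~\ref{sec:converse} shows that Theorem~\ref{thm:1} is sharp.

\section{Outline of the proof of Theorem~\ref{thm:1}}\label{sec:out1}

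We first need a field which contains the $z_j$ and all algebraic functions of them. Fix positive real numbers $\rho_1,\dots,\rho_n$ which are linearly independent over $\Q$. A {\em chart\/} is a tuple $x=(q^{a_1},\dots,q^{a_n})$, where $a_1,\dots,a_n$ is a basis of $\Q^n$ with $\rho\cdot a_i>0$ for all $i$. For a ring $A$, put $A((x)):=A[[x]][(x_1\cdots x_n)^{-1}]$. For a subring $\La$ of $\C$, let
$$
\cR_\La:=\bigcup_{A,\,x}A((x)),\qquad \cR:=\cR_\C,
$$
where $x$ runs through all charts and $A$ through all finitely generated $\La$-subalgebras of $\C$. By Lemma~\ref{lem:field} in Section~\ref{sec:aux}, these are algebraically closed fields containing $\C$. They carry the valuation $v\big(\sum f_mq^m\big):=\min\{\rho\cdot m:f_m\ne0\}$, with residue field $\C$.

Let $z\in\Q[[q]]^n$ be non-degenerate, and let $\cA$ be the algebraic closure of $\C(z)$ in $\cR$. Then
\begin{equation}\label{eq:eisenstein}
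z\in\La[[q]]^n\quad\text{implies}\quad\cA\subseteq\cR_\La.
\end{equation}
An element of $\cA$ with coefficients in $\Qb$ is algebraic over $\Q(z)$, because a polynomial relation amounts to a system of linear equations over $\Qb$. The $\dd z_j$ form a basis of the space $\bigoplus_i\cR\,\dd q_i/q_i$ of $1$-forms. We call a form {\em algebraic} if its coefficients in this basis lie in $\cA$. The algebraic forms are thus identified with the K\"ahler differentials of $\cA$ over $\C$.

Now let $\al$ be irrational and admissible. We scale $\al$ so that one of its coordinates is $1$. Then $\al\in K^n$, and the forms $\om_\si:=\om_{\si(\al)}$, for the embeddings $\si:K\to\Qb$, are pairwise non-proportional. The group $\Gal(\Qb/\Q)$ acts on Taylor coefficients and fixes $z$. Hence all the $\si(\al)$ are admissible. Let $B$ be the finite extension of $\Qb(z)$ generated by the ratios of the coefficients $w_j$ of each $\om_\si$. We can write
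\begin{equation}\label{eq:feta}
\om_\si=f_\si\eta_\si,\qquad\eta_\si\in\Omega^1_{B/\Qb},
\end{equation}
where $f_\si$ is one of the non-zero coefficients of $\om_\si$.

Choose a smooth affine variety $U$ over $\Qb$ with function field $B$, so small that the $z_j$ and the $\eta_\si$ are regular on $U$, and that $\eta_\si\wedge\eta_{\si'}$ vanishes nowhere on $U$ for $\si\ne\si'$. Choose a smooth projective compactification $X$ of $U$ such that $D=X\setminus U$ is a simple normal crossing divisor. Let $L_\si\subset\Omega^1_X(\log D)$ be the saturated subsheaf of rank one determined by $\eta_\si$. It is a line bundle, since it is reflexive. We write $L$ and $\eta$ for $L_\si$ and $\eta_\si$ when $\si$ is the inclusion.

\begin{lem}\label{lem:psef}
Suppose that $z\in\Z_{(p)}[[q]]^n$ for infinitely many primes $p$ which do not split completely in $K$. Then $L$ is pseudo-effective.
\end{lem}

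To state the next lemma, let $E$ be a totally real field of degree $d\ge2$, let $\Ga$ be a neat congruence subgroup of $\SL_2(E)$, and let $\pi:\HH^d\to Y=\Ga\backslash\HH^d$ be the projection. We view $\HH^d$ as a subset of $E\otimes\C=\C^d$. Let $\overline Y$ be a smooth projective toroidal compactification of $Y$ (see \cite{AMRT}), and let $y$ be a boundary point above the cusp $\infty$. There is a basis $\la_1,\dots,\la_d$ of $E$ over $\Q$ such that the equation
\begin{equation}\label{eq:Qk}
\tau=\frac1{2\pi\ii}\sum_{k=1}^d\la_k\log Q_k
\end{equation}
defines holomorphic functions $Q_k$ near $y$ with the following properties: the $Q_k-Q_k(y)$ are local coordinates, the boundary is given by $Q_1\cdots Q_d=0$, and $\la_k$ is totally positive whenever $Q_k(y)=0$.

A point $\Psi$ of a complex projective variety with values in $\cA$ extends to the valuation ring of $v$. The image $y$ of the closed point is called the {\em centre} of $\Psi$. By Lemma~\ref{lem:field}, there is a chart $x$ such that $\Psi$ maps the coordinate ring of an affine neighbourhood of $y$ to $\C[[x]]$. It therefore induces a homomorphism $\Psi^*:\widehat\cO_y\to\C[[x]]$ on the completed local ring.

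\begin{lem}\label{lem:cusp}
Suppose that $L$ is pseudo-effective and that $z\in\La[[q]]^n$. Then either $\om_\al$ is algebraic, or there are $E$, $Y$, $y$ as above, an embedding $\iota:E\to\R$ and a point $\Psi\in Y(\cA)$ with centre $y$, such that the $\Psi^*Q_k$ are non-zero elements of $\cR_\La$ and
\begin{equation}\label{eq:pullback}
\sum_{k=1}^d\iota(\la_k)\frac{\dd\Psi^*Q_k}{\Psi^*Q_k}=c_0\,\om_\al\qquad\text{for some }c_0\in\C^\times.
\end{equation}
\end{lem}

Assume from now on the hypotheses of Theorem~\ref{thm:1}. Since $K\ne\Q$, infinitely many primes do not split completely in $K$. Hence Lemmas~\ref{lem:psef} and~\ref{lem:cusp} apply, with $\La=\Z[1/N]$.

Suppose first that $\om_\al$ is algebraic. Then so are its conjugates. The conjugates of $\al$ span $V\otimes\Qb$, so that $\om_m=\dd q^m/q^m$ is algebraic for all $m\in V\cap\Z^n$. The next lemma gives case~(a) of the theorem.

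\begin{lem}\label{lem:toric}
If $z\in\Z[1/N][[q]]^n$, $m\in\Z^n$, and $\om_m$ is algebraic, then $q^m\in\cA$.
\end{lem}

Suppose now that the second alternative of Lemma~\ref{lem:cusp} holds. By Lemma~\ref{lem:field}, we have
$$
\Psi^*Q_k=b_kq^{m_k}u_k,\qquad b_k\in\C^\times,\quad m_k\in\Q^n,\quad u_k\in1+(x)A[[x]],
$$
for a chart $x$ and a finitely generated $\La$-algebra $A$. Put $\xi:=\sum_k\la_km_k\in E^n$. If we separate the constant terms in \eqref{eq:pullback} from the others, we get
\begin{equation}\label{eq:split}
\iota(\xi)=c_0\al\qquad\text{and}\qquad\sum_{k=1}^d\iota(\la_k)\frac{\dd u_k}{u_k}=0.
\end{equation}

\begin{lem}\label{lem:units}
Let $A\subset\C$ be a finitely generated ring, and let $u_1,\dots,u_d\in1+(x)A[[x]]$. Suppose that $\sum_k\beta_k\,\dd u_k/u_k=0$ for algebraic numbers $\beta_k$ which are linearly independent over $\Q$. Then $u_1=\dots=u_d=1$.
\end{lem}

Thus the $\Psi^*Q_k$ are monomials. In particular, $\Psi^*$ comes from a holomorphic map of a small polydisc, with coordinates $x$, to $\overline Y$. Away from the coordinate hyperplanes, this map is $\pi(\tau)$, where
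\begin{equation}\label{eq:tau}
\tau=\tau^0+\frac1{2\pi\ii}\sum_{i=1}^n\xi_i\log q_i
\end{equation}
for some $\tau^0\in E\otimes\C$. Put $M:=\sum_i\Q\xi_i\subseteq E$ and $W:=\tau^0+M\otimes\C$. By \eqref{eq:split}, we have $\dim M=r$, and this is also the rank of the vectors $m_k$. The element $\sum_i\rho_i\xi_i=\sum_kv(\Psi^*Q_k)\la_k$ of $M\otimes\R$ is totally positive, because $v(\Psi^*Q_k)$ is positive if $Q_k(y)=0$ and is zero otherwise. Hence $M$ contains a totally positive element $\xi_0$.

Let $Z\subseteq Y$ be the irreducible closed subvariety whose generic point is the image of $\Psi$, so that $\Psi$ embeds $\C(Z)$ in $\cA$. The transcendence degree of a subfield of $\cA$ over $\C$ is the rank of the differentials of its elements. The differentials of the elements of $\C(Z)$ span the same space over $\cR$ as the forms $\dd\Psi^*Q_k/\Psi^*Q_k=\om_{m_k}$. Hence $\dim Z=r$. The points \eqref{eq:tau} fill an open subset of the convex set $W\cap\HH^d$, and $\pi$ maps them to $Z$. By analytic continuation, $\pi(W\cap\HH^d)\subseteq Z$.

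\begin{lem}\label{lem:affine}
Let $M\subseteq E$ be a $\Q$-subspace of dimension $r$ containing a totally positive element $\xi_0$, and let $W$ be a translate of $M\otimes\C$. Suppose that $\pi(W\cap\HH^d)$ lies in an irreducible closed algebraic subvariety $Z$ of $Y$ of dimension $r$. Then $\xi_0^{-1}M$ is a subfield of $E$, and $W$ contains a point $\zeta$ of $E$.
\end{lem}

By \eqref{eq:split}, $\iota$ maps the field $\xi_0^{-1}M$ onto $K$. So $K$ is totally real of degree $r$, and we identify the two fields. Write the points of $W$ as $\tau=\zeta+\xi_0\tau'$, with $\tau'\in K\otimes\C$, and put $\mu:=\xi/\xi_0\in K^n$. Since the $\mu_i$ span $K$, equation \eqref{eq:tau} takes the form \eqref{eq:subst} for $\tau'$, with suitable constants $\log c_i$. The transformation $\tau'\mapsto\zeta+\xi_0\tau'$ is given by a matrix over $E$ with totally positive determinant. Therefore the restriction to $W$ of a modular form for $\Ga$ is a Hilbert modular form for $K$ in the variable $\tau'$. It follows that $\C(Z)$ is a field of Hilbert modular functions for $K$, and that its embedding in $\cA$ is given by \eqref{eq:subst}.

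Since $\sum_i\rho_i\mu_i$ is totally positive, \eqref{eq:subst} turns every Hilbert modular form for $K$ into a convergent power series in a suitable chart. (Take the chart constructed in the proof of Lemma~\ref{lem:field}(i).) The field of all Hilbert modular functions for $K$ has transcendence degree $r$. It is thus algebraic over $\C(Z)$, and hence it lies in $\cA$. This is case (b) of the theorem.

Finally, let $r=n$. In both cases we have found a subfield of $\cA$ of transcendence degree $n$, over which the $z_j$ must be algebraic. Its elements are quotients of convergent series. The ring of convergent series is algebraically closed in $\C[[x]]$, so that the $z_j$ converge in some chart. As series in $q$, they then converge absolutely at a point with non-zero coordinates, and hence near the origin. This completes the deduction of Theorem~\ref{thm:1}.

\section{Outline of the proof of Theorem~\ref{thm:2}}\label{sec:out2}

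Only Lemmas~\ref{lem:psef} and~\ref{lem:cusp} are needed here. The hypothesis of Theorem~\ref{thm:2} is that of Lemma~\ref{lem:psef}, so $L$ is pseudo-effective. We apply Lemma~\ref{lem:cusp} with $\La=\Q$. If $\om_\al$ is algebraic, we are in case (a). Otherwise, by \eqref{eq:Qk}, the left-hand side of \eqref{eq:pullback} is the pull-back of $2\pi\ii\,\dd\tau_\iota$ under $\Psi$. The first equation in \eqref{eq:split} did not depend on any integrality. It shows that the ratios of the $\al_i$ lie in $\iota(E)$. This is case (b).

In case (b), the field $K$ is totally real. Under the assumptions of Corollary~\ref{coro:2}, both cases are therefore excluded, and the corollary follows.

\section{The Cartier operator and foliations}\label{sec:tools}

We collect here the results that we take from the literature.

Let $\cK$ be a field of characteristic $p$ with $[\cK:\cK^p]=p^n$. Elements $z_1,\dots,z_n$ form a $p$-basis of $\cK$ if and only if their differentials form a basis of $\Omega^1_\cK$. They are then algebraically independent over every perfect subfield. For the following, see \cite{seshadri}.

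\begin{prop}[\sc Cartier]\label{prop:cartier}
There is an additive map $\mathbf C$ from closed $1$-forms over $\cK$ to $1$-forms such that $\mathbf C(a^p\,\dd u/u)=a\,\dd u/u$ for all $a\in\cK$ and $u\in\cK^\times$. For every closed form $\om$ and every derivation $\partial$ of $\cK$, we have
\begin{equation}\label{eq:cartier}
\big((\mathbf C\om)(\partial)\big)^p=\om(\partial^p)-\partial^{p-1}\big(\om(\partial)\big).
\end{equation}
\end{prop}

A line bundle is {\em pseudo-effective} if its class is a limit of classes of effective $\Q$-divisors. We use the following criterion \cite[Theorem~2.2]{BDPP}.

\begin{prop}[\sc Boucksom--Demailly--P\u aun--Peternell]\label{prop:BDPP}
Let $L$ be a line bundle on a complex projective manifold $X$ of dimension $n$. If $L$ is not pseudo-effective, then there are a projective manifold $X'$, a birational morphism $g:X'\to X$ and ample divisors $H_1,\dots,H_{n-1}$ on $X'$ with $g^*L\cdot H_1\cdots H_{n-1}<0$.
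\end{prop}

Let $\Ga$ be an irreducible lattice in $\operatorname{PSL}_2(\R)^d$, $d\ge2$. The quotient $\Ga\backslash\HH^d$ is a quasi-projective variety. Each equation $\dd\tau_k=0$ defines an algebraic foliation on it, called {\em tautological}. The next statement is the main result of \cite{touzet} for logarithmic foliated pairs, in the non-abundant case.

\begin{prop}[\sc Touzet]\label{prop:touzet}
Let $\cF$ be a possibly singular foliation of codimension one on a complex projective manifold $X$, with conormal bundle $N^*_\cF$. Let $H$ be a possibly empty simple normal crossing divisor which is invariant under $\cF$. Suppose that $N^*_\cF\otimes\cO(H)$ is pseudo-effective, and that none of its positive powers has a non-zero section. Then there are an irreducible lattice $\Ga\subset\operatorname{PSL}_2(\R)^d$, $d\ge2$, and a morphism $X\setminus H\to\Ga\backslash\HH^d$ under which $\cF$ is the pull-back of a tautological foliation.
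\end{prop}

The morphism is algebraic by Borel's extension theorem \cite{borel}. If $\Ga$ is not cocompact, then, up to conjugation, it is commensurable with the Hilbert modular group of a totally real field of degree $d$ (see \cite{margulis}). On a Hilbert modular variety, rational functions are quotients of modular forms. By the $q$-expansion principle \cite{rapoport}, the Fourier coefficients of a Hilbert modular form for a congruence subgroup lie in a finitely generated ring.

Lastly, we need Grothendieck's $p$-curvature conjecture in rank one; see \cite{chud}, \cite{andre2} and \cite[Theorem~2.9]{bost}.

\begin{prop}[\sc Chudnovsky--Chudnovsky, Andr\'e, Bost]\label{prop:chud}
Let $\om$ be a closed regular $1$-form on a smooth connected variety over $\Qb$. If the connection $\dd-\om$ has zero $p$-curvature at all places above almost all primes, then $\om=\dd u/u$ for an algebraic function $u$.
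\end{prop}

\section{Auxiliary lemmas}\label{sec:aux}

The first lemma is a well-known form of the theorems of Puiseux and Eisenstein in several variables. We include the proof because we need to control the coefficients.

\begin{lem}\label{lem:field}
\textup{(i)} Given finitely many $m\in\Q^n$ with $\rho\cdot m\ge0$, there is a chart in which all the $q^m$ are monomials with non-negative integer exponents.

\textup{(ii)} Every non-zero $f\in A((x))$ can be written as $f=bq^mu$, where $b\in A\setminus\{0\}$ and $u\in1+(x')A[1/b][[x']]$ for some chart $x'$.

\textup{(iii)} $\cR_\La$ is an algebraically closed field, whose valuation ring is the directed union of the rings $A[[x]]$.
\end{lem}

\begin{proof}
(i) If $m\ne0$, then $\rho\cdot m>0$. Choose a basis $\rho^{(1)},\dots,\rho^{(n)}$ of $\Q^n$ spanning a cone with $\rho$ in its interior, and so close to $\rho$ that $\rho^{(i)}\cdot m\ge0$ for all given $m$. The dual basis, divided by a sufficiently divisible positive integer, defines the desired chart. In particular, any two rings $A[[x]]$ lie in a third one.

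(ii) Let $x=(q^{a_1},\dots,q^{a_n})$. By Dickson's lemma, there are finitely many exponents $s_1,s_2,\dots$ occurring in $f$ such that every exponent of $f$ lies in some $s_j+\sum_i\Z_{\ge0}a_i$. Let $m$ be the $s_j$ for which $\rho\cdot s_j$ is least, and let $b$ be its coefficient. Now apply (i) to the $a_i$ and the $s_j-m$.

(iii) By (i) and (ii), $\cR_\La$ is a field with the stated valuation ring. Its residue field is $\C$, and its value group is divisible. It is henselian: a simple root of the reduction of a polynomial over $A[[x]]$ lifts to $A[[x]]$, once this root and the inverse of the value of the derivative are adjoined to $A$. A henselian valued field with divisible value group and algebraically closed residue field of characteristic zero is algebraically closed.
\end{proof}

\begin{lem}\label{lem:nofirst}
Let $\al$ be irrational. If $g\in\cR$ and $\dd g\wedge\om_\al=0$, then $g\in\C$. In particular, a closed form in $\cR\,\om_\al$ is a constant multiple of $\om_\al$.
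\end{lem}

\begin{proof}
If $g=\sum g_mq^m$, then $\dd g\wedge\om_\al=\sum g_mq^m\,\om_m\wedge\om_\al$. No non-zero rational vector $m$ is proportional to $\al$.
\end{proof}

Let $\cB\subset\cR$ be the field generated over $\Qb$ by the $q_i$, the $z_j$ and the $\partial z_j/\partial q_i$. It contains the coefficients $w_j$ of all forms $\om_\beta$ with $\beta\in\Qb^{\,n}$. Below, reductions of varieties over $\Qb$ refer to a fixed model.

\begin{lem}\label{lem:reduction}
Let $\cP$ be the set of primes $p$ with $z\in\Z_{(p)}[[q]]^n$. Let $U$ be a smooth affine variety over $\Qb$ whose function field is a finite extension of $\Qb(z)$ inside $\cB$, and on which the $z_j$ are regular. Let $S\subset\cB^\times$ be finite. Then there is a chart $x$ with the following property.

For almost all $p\in\cP$, and for every place $\pp$ of $\Qb$ above $p$, with residue field $\kappa$, reduction of coefficients embeds the function field of $U_\kappa$ in the fraction field $\cK$ of $\kappa[[x]]$, and maps $S$ to $\cK^\times$. Moreover, $z_1,\dots,z_n$ is a $p$-basis of both fields.
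\end{lem}

\begin{proof}
Put $\La:=\Z[1/p:p\notin\cP]$, and add the Jacobian of $z$ to $S$. By Lemma~\ref{lem:field}(ii), there are a chart $x$, in which the $q_i$ are monomials, and a finitely generated $\La$-algebra $A\subset\Qb$, such that $A((x))$ contains generators of the coordinate ring of the model of $U$, as well as the elements of $S$ and their inverses. For almost all $p\in\cP$, the ring $A$ is integral at $\pp$, and $U_\kappa$ is smooth and connected of dimension $n$. We obtain a homomorphism $\cO(U_\kappa)\to\kappa((x))$.

The Jacobian of $z$ with respect to $x$ differs from that with respect to $q$ by a non-zero rational multiple of a monomial. Hence its reduction is non-zero for almost all $p\in\cP$, and $z$ is a $p$-basis of $\cK$. The image of $\cO(U_\kappa)$ then has transcendence degree $n$, so that the homomorphism is injective. The $\dd z_j$ are linearly independent over $\kappa(U_\kappa)$ because their images are independent over $\cK$.
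\end{proof}

In this situation, every derivation of $\kappa(U_\kappa)$ extends uniquely to $\cK$.

\begin{lem}\label{lem:qexp}
Let $y\in\overline Y$ and $Q_1,\dots,Q_d$ be as in \eqref{eq:Qk}, and let $g_1,\dots,g_d$ be rational functions which are local parameters at $y$. Then $Q_1,\dots,Q_d\in A[[g_1,\dots,g_d]]$ for a finitely generated ring $A\subset\C$.
\end{lem}

\begin{proof}
Put $t_k:=Q_k-Q_k(y)$. A modular form $G$ has an expansion $\sum_\nu G_\nu\prod_kQ_k^{\Tr(\nu\la_k)}$, where $\nu$ runs through $0$ and the totally positive elements of a lattice, and where the $G_\nu$ lie in a finitely generated ring. If $Q_k(y)=0$, then $\la_k$ is totally positive. So $\Tr(\nu\la_k)$ is non-negative and takes each value for only finitely many $\nu$. There is at least one such $k$. Hence $G\in A[[t]]$ for a finitely generated ring $A$.

Write $g_j=G/G'$ with modular forms $G,G'$. Order the monomials in $t$ by degree and then lexicographically, and let $a$ be the first non-zero coefficient of $G'$. The equation $g_jG'=G$ shows by induction that $g_j\in A[1/a][[t]]$. It remains to invert the change of coordinates from $t$ to $g$, for which we adjoin the inverse of its Jacobian at $y$.
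\end{proof}

\section{Proof of Lemma~\ref{lem:psef}}\label{sec:psef}

We apply Lemma~\ref{lem:reduction} to $U$ and to the set of the $f_\si$ in \eqref{eq:feta}. Let $p\in\cP$ be a prime which does not split completely in $K$, and which is so large that, at every place above it, the following hold in addition: $X_\kappa$ is smooth and connected, $D_\kappa$ has simple normal crossings, each $L_\si$ reduces to a subbundle of $\Omega^1(\log D_\kappa)$ outside a subset of codimension two, and $\eta_\si\wedge\eta_{\si'}$ vanishes nowhere on $U_\kappa$ for $\si\ne\si'$. We also take $p$ unramified in $K$.

There are a place $\pp$ above $p$ and a Frobenius element $\phi\in\Gal(\Qb/\Q)$ at $\pp$ which is not the identity on $K$. Put $\si_j:=\phi^{-j}|_K$. This sequence has some period $e\ge2$, and $\si_j\ne\si_{j+1}$ for all $j$. We write $\om_j$, $\eta_j$, $f_j$, $L_j$ for the reductions modulo $\pp$ of the objects attached to $\si_j$.

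In the chart $x$, we have $\om_\si=\sum_i\si(\beta_i)\,\dd x_i/x_i$ with certain $\beta_i\in K$, whose conjugates are $\pp$-integral for large $p$. Since $\si_j(\beta_i)\equiv\si_{j+1}(\beta_i)^p$ modulo $\pp$, Proposition~\ref{prop:cartier} gives $\mathbf C\om_j=\om_{j+1}$. By \eqref{eq:cartier}, every rational vector field $\partial$ on $X_\kappa$ thus satisfies
\begin{equation}\label{eq:key}
f_{j+1}^p\,\eta_{j+1}(\partial)^p=f_j\,\eta_j(\partial^p)-\partial^{p-1}\big(f_j\,\eta_j(\partial)\big)
\end{equation}
in $\cK$. We shall show that
$$
h_j:=\om_{j+1}^{\otimes p}\otimes\om_j^{\otimes-1}=\frac{f_{j+1}^p}{f_j}\;\eta_{j+1}^{\otimes p}\otimes\eta_j^{\otimes-1}
$$
is a global section of $L_{j+1}^{\otimes p}\otimes L_j^{\otimes-1}$ on $X_\kappa$. It is clearly non-zero.

\subsection{First step: the interior}
Near any point of $U_\kappa$, the forms $\eta_j$ and $\eta_{j+1}$ are part of a basis of the cotangent bundle. So there is a regular vector field $\partial$ with $\eta_j(\partial)=0$ and $\eta_{j+1}(\partial)=1$. For this choice, \eqref{eq:key} reads $f_{j+1}^p/f_j=\eta_j(\partial^p)$. Hence $f_{j+1}^p/f_j$ is a rational function on $X_\kappa$, and it is regular on $U_\kappa$. As the $\eta_j$ generate the $L_j$ on $U_\kappa$, the section $h_j$ is regular there. We also note that
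\begin{equation}\label{eq:kummer}
f_j^{p^e-1}=\prod_{l=0}^{e-1}\left(\frac{f_{j+l+1}^p}{f_{j+l}}\right)^{p^l}\in\kappa(X_\kappa)^\times.
\end{equation}

\subsection{Second step: the boundary}
Let $\cO$ be the local ring of $X_\kappa$ at the generic point of a component of $D_\kappa$. Here $L_j$ and $L_{j+1}$ may become proportional, so that the previous argument does not apply. Replace each $\eta_j$ by a generator of $L_j$ over $\cO$. This multiplies $f_j$ by a rational function, and it does not affect $h_j$ or the validity of \eqref{eq:key} and \eqref{eq:kummer}.

Let $\partial$ be a logarithmic vector field, that is, a derivation of $\cO$ which preserves the maximal ideal. Then $\partial^p$ is also logarithmic, so that $\eta_j(\partial)$ and $\eta_j(\partial^p)$ lie in $\cO$. Furthermore, $\partial g/g\in\cO$ for every non-zero rational function $g$. We take $g=f_j^{p^e-1}$ and find
$$
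\frac{\partial f_j}{f_j}=-\frac{\partial g}g\in\cO.
$$
Thus $\partial$ preserves the module $f_j\cO\subset\cK$, and the right-hand side of \eqref{eq:key} lies in $f_j\cO$. Since $L_{j+1}$ is a subbundle of $\Omega^1(\log D_\kappa)$ over $\cO$, we can choose $\partial$ with $\eta_{j+1}(\partial)=1$. Then $f_{j+1}^p/f_j\in\cO$.

So $h_j$ is regular in codimension one, and hence everywhere. The product $\prod_{j=0}^{e-1}h_j^{p^j}$ is a non-zero global section of $L_0^{\otimes(p^e-1)}$.

\subsection{Third step: return to characteristic zero}
Suppose that $L$ is not pseudo-effective, and choose $g:X'\to X$ and $H_1,\dots,H_{n-1}$ as in Proposition~\ref{prop:BDPP}. By specialisation, we may take them to be defined over $\Qb$. At all places above almost all primes, $X'$ has smooth connected reduction, $g$ remains birational, the $H_i$ remain ample, and the number $g^*L\cdot H_1\cdots H_{n-1}$ is unchanged. By hypothesis, the prime $p$ above can be taken arbitrarily large. Then a positive power of $g^*L$ has a non-zero section on $X'_\kappa$, so that this number is non-negative. This contradiction proves the lemma.

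\begin{Remark}
The series $z$ were only used to provide closed forms $\om_j$ with $\mathbf C\om_j=\om_{j+1}$. Suppose instead that we are given finitely many foliations of codimension one over $\Qb$, and that, for infinitely many $p$, one of them, $\cF$, belongs to a cycle of length $e\ge2$ which they form under the Cartier transform of \cite{MP}. This means that they are defined modulo $\pp$ by closed rational forms $\theta_j$ with $\mathbf C\theta_j=b_j\theta_{j+1}$, $b_j\ne0$. The equations $a_jb_j=a_{j+1}^p$ can be solved in a Kummer extension of degree dividing $p^e-1$, and the forms $\om_j=a_j^p\theta_j$ have the required property. By the above proof and the beginning of the next section, $\cF$ is then defined by a closed algebraic form or is the pull-back of a tautological foliation.
\end{Remark}

\section{Proof of Lemma~\ref{lem:cusp}}\label{sec:cusp}

We work over $\C$. The form $\eta$ is a multiple of the closed form $\om_\al$. It is therefore integrable, and it defines a foliation $\cF$ on $X$. We have $L=N_\cF^*\otimes\cO(H)$, where $H$ is the union of the components of $D$ which are invariant under $\cF$.

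\subsection{First part: some power of $L$ has a section}
Let $g\,\eta^{\otimes k}$ be a non-zero section of $L^{\otimes k}$, $k\ge1$. Take a projective manifold $X'$, generically finite over $X$, with function field $\C(X)(g^{1/k})\subset\cA$, on which the preimage $D'$ of $D$ has simple normal crossings. Then $g^{1/k}\eta$ is a regular section of the pull-back of $L$, because its $k$-th power is regular. Hence it is a global section of $\Omega^1_{X'}(\log D')$. Such forms are closed \cite[Corollaire~3.2.14]{deligne}. By Lemma~\ref{lem:nofirst}, $\om_\al$ is a constant multiple of $g^{1/k}\eta$, and so it is algebraic.

\subsection{Second part: no power of $L$ has a section}
Now Proposition~\ref{prop:touzet} applies. It gives a point of $\Ga\backslash\HH^d$ with values in $\C(X)\subset\cA$. Since $\cA$ is algebraically closed, this point lifts to every finite cover. We may therefore replace $\Ga$ by any commensurable lattice. We choose $\Ga$ torsion-free, and, if it is not cocompact, we take a neat congruence subgroup of $\SL_2(E)$ for a totally real field $E$. Let $\Psi\in Y(\cA)$ be the resulting point of $Y=\Ga\backslash\HH^d$, and let $\dd\tau_\iota=0$ be the tautological foliation in question. Let $\overline Y$ be $Y$ itself in the compact case, and a smooth projective toroidal compactification otherwise. Let $y\in\overline Y$ be the centre of $\Psi$.

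Near $y$, the form $\dd\tau_\iota$ generates a line subbundle of the cotangent bundle of $\overline Y$ with logarithmic poles along the boundary; at boundary points, this follows from \eqref{eq:Qk}. The subbundle is algebraic. If $\theta$ is an algebraic generator near $y$, then $\dd\tau_\iota$ is the product of $\theta$ and a unit of $\widehat\cO_y$. Since $\cF$ is the pull-back of the tautological foliation, $\Psi^*\theta$ is a non-zero multiple of $\om_\al$. Consequently,
\begin{equation}\label{eq:nonzero}
\Psi^*(\dd\tau_\iota)\in\cR^\times\om_\al.
\end{equation}

If $y$ were in $Y$, then a branch of $\tau_\iota$ would be an element of $\widehat\cO_y$. By \eqref{eq:nonzero}, its pull-back would be a non-constant $g\in\cR$ with $\dd g\wedge\om_\al=0$, contrary to Lemma~\ref{lem:nofirst}. Hence $Y$ is not compact and $y$ is a boundary point. After conjugating $\Ga$ in $\SL_2(E)$, we may assume that $y$ lies above $\infty$.

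The $\Psi^*Q_k$ are non-zero, because $Q_1\cdots Q_d$ is a local equation of the boundary and $\Psi$ is a point of $Y$. The left-hand side of \eqref{eq:pullback} is the closed form $2\pi\ii\,\Psi^*(\dd\tau_\iota)$. So \eqref{eq:pullback} follows from \eqref{eq:nonzero} and Lemma~\ref{lem:nofirst}.

Finally, let $g_1,\dots,g_d$ be algebraic local parameters at $y$. The $\Psi^*g_j$ lie in $\cA$, and they vanish or have positive valuation. By \eqref{eq:eisenstein} and Lemma~\ref{lem:field}, they lie in $(x)A[[x]]$ for some chart $x$ and some finitely generated $\La$-algebra $A$. Lemma~\ref{lem:qexp} now shows that $\Psi^*Q_k\in\cR_\La$. The lemma is proved.

\section{Proof of Lemma~\ref{lem:toric}}\label{sec:toric}

The coefficients of $\om_m$ in the basis $\dd z_j$ generate a finite extension of $\Qb(z)$ inside $\cB$. Let $U$ be a smooth affine model of it on which the $z_j$ and $\om_m$ are regular. We apply Lemma~\ref{lem:reduction} with $S=\{q^m\}$. At all places above almost all primes, the reduction of $q^m$ is a non-zero horizontal section of $\dd-\om_m$ with values in $\cK$. For a vector field $\partial$ on $U_\kappa$, the $p$-curvature acts on $\cK$ as multiplication by a function on $U_\kappa$, and it annihilates horizontal sections. It is therefore zero. By Proposition~\ref{prop:chud}, there is $u\in\cA^\times$ with $\dd u/u=\om_m$. Then $\dd(q^m/u)=0$, so that $q^m\in\C u\subset\cA$.

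\section{Proof of Lemma~\ref{lem:units}}\label{sec:units}

Suppose that some $u_k-1$ has a non-zero coefficient $a$. By the Nullstellensatz, the $\Qb$-algebra generated by $A$ and $1/a$ in $\C$ has a $\Qb$-homomorphism to $\Qb$. Applying it to the coefficients preserves the relation and keeps $a$ non-zero. We may thus assume that $A$ and the $\beta_k$ lie in a number field $K_1$ which is Galois over $\Q$.

Let $\si\in\Gal(K_1/\Q)$. By Chebotarev's theorem, there are infinitely many primes $\pp$ of $K_1$ with Frobenius element $\si^{-1}$. For almost all of them, the relation can be reduced modulo $\pp$, and $\beta_k\equiv\si(\beta_k)^p$. The Cartier operator then gives
$$
\sum_{k=1}^d\si(\beta_k)\frac{\dd u_k}{u_k}\equiv0\pmod\pp.
$$
Each coefficient of the left-hand side is divisible by infinitely many primes, and hence it is zero. This holds for all $\si$. The matrix $(\si(\beta_k))_{\si,k}$ has rank $d$, since the $\beta_k$ are linearly independent over $\Q$. So $\dd u_k=0$ for all $k$, which contradicts $a\ne0$.

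\section{Proof of Lemma~\ref{lem:affine}}\label{sec:affine}

The lemma is a special case of the description of bi-algebraic subvarieties of Shimura varieties by Ullmo and Yafaev \cite{UY}. We give a direct proof. Put $W_0:=W\cap\HH^d$. This set is convex, and it is non-empty because $\xi_0$ is totally positive. Let $\Ga_W$ be its stabiliser in $\Ga$.

\subsection{First step}
We claim that some element of $\Ga_W$ does not fix the cusp $\infty$.

The analytic set $\pi^{-1}(Z)$ has pure dimension $r$, so that $W_0$ is one of its irreducible components. Let $Z^\circ$ be the smooth locus of $Z$. Then $\pi^{-1}(Z^\circ)\to Z^\circ$ is a Galois covering with group $\Ga$, and the dense open subset $W^\circ:=W_0\cap\pi^{-1}(Z^\circ)$ of $W_0$ is one of its connected components. Hence $Z^\circ=\Ga_W\backslash W^\circ$.

The function
$$
\psi(\tau):=-\Big(\prod_\si\operatorname{Im}\tau_\si\Big)^{1/d}
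$$
on $\HH^d$ is negative. It is convex, and therefore plurisubharmonic. It is invariant under the upper triangular matrices in $\Ga$, whose diagonal entries are units. If the claim were false, $\psi$ would descend to a negative plurisubharmonic function on $Z^\circ$. Such a function extends to a smooth compactification, and so it is constant. But $\psi(\tau+\ii t\xi_0)\to-\infty$ as $t\to+\infty$, so that $\psi$ is not constant on $W_0$. This proves the claim.

\subsection{Second step}
Take $\ga\in\Ga_W$ with $\ga(\infty)\ne\infty$. It acts by
$$
\ga(\tau)=\ga(\infty)-\frac{\varepsilon}{\tau-\zeta},\qquad\text{with }\zeta\in E\text{ and }\varepsilon\in E^\times.
$$
Put $t_\si:=\tau_\si-\si(\zeta)$. Since $\si(\xi_0)\ne0$, no $t_\si$ is constant on $W$. Consider the affine functions $a+\sum_\si a_\si t_\si$ which vanish on $W$. Such a function is determined by the $a_\si$, and the space of all of them is spanned by those non-zero ones whose support $S=\{\si:a_\si\ne0\}$ is minimal.

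Take a function with minimal support $S$. As $\ga(W_0)=W_0$, the rational function $\sum_{\si\in S}a_\si\si(\varepsilon)/t_\si$ is constant on $W$. The pole of each term must cancel against that of another one. Hence there are $\si\ne\si'$ in $S$ and $b\in\C^\times$ such that $t_\si-bt_{\si'}$ vanishes on $W$. By minimality, our function is a multiple of $t_\si-bt_{\si'}$.

So $W$ is defined by equations of the form $t_\si=bt_{\si'}$. In particular, $\zeta\in W$. Moreover, the dimension $r$ of $W$ is the number of proportionality classes of the linear forms $\si|_M$. Two embeddings of $E$ are proportional on $M$ if and only if they agree on the field $K'$ generated by $\xi_0^{-1}M$. Hence $[K':\Q]=r$, and $K'=\xi_0^{-1}M$. This proves the lemma.

\section{The sharpness of Theorem~\ref{thm:1}}\label{sec:converse}

Let $r=n$. If the $z_j$ are algebraic over $\Q(q)$, then every vector is admissible. If they are algebraic over the field of Hilbert modular functions, then $\om_\al$ is a constant multiple of one of the $\dd\tau_\si$. In this case, $\al$ is admissible because the tautological foliations are algebraic. So each conclusion of Theorem~\ref{thm:1} implies its hypothesis on $\al$.

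Case (b) occurs for every totally real field $K$ of degree $n\ge2$. Indeed, the spaces of modular forms of parallel even weight for the Hilbert modular group of $K$ have bases with rational integer Fourier coefficients \cite{rapoport}. Choose $n$ algebraically independent quotients of such forms, and apply \eqref{eq:subst} with a totally positive basis $\mu$ and with all $\log c_i=0$. After replacing some of the quotients by their reciprocals, Lemma~\ref{lem:field} puts them in $\Z[1/N][[x]]$ for some $N$ and some chart $x$. With $x$ as the new variables $q$, they satisfy the hypotheses of the theorem.

Finally, admissibility alone is a very weak condition. Let $K=\Q(\sqrt\delta)$ be any quadratic field, let $P_1,P_2\in K[z_1,z_2]$ be any polynomials with constant term $1$, and put
$$
\eta:=\sqrt\delta\,P_1\frac{\dd z_1}{z_1}+P_2\frac{\dd z_2}{z_2}.
$$
The equation $\dd(f\eta)=0$ has a unique solution $f\in K[[z_1,z_2]]$ with constant term $1$, because it determines $(m_1-\sqrt\delta\,m_2)$ times the coefficient of $z_1^{m_1}z_2^{m_2}$ in terms of earlier coefficients. Being closed, the form $f\eta$ can be written as
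$$
f\eta=\sqrt\delta\,\frac{\dd z_1}{z_1}+\frac{\dd z_2}{z_2}+\dd\big(\sqrt\delta\,g_1+g_2\big),
$$
with $g_1,g_2\in\Q[[z_1,z_2]]$ without constant terms. Put $q_i:=z_i\exp(g_i)$. The inverse series $z(q)$ has rational coefficients, and $(\sqrt\delta,1)$ is admissible for it. Thus every foliation $\eta=0$ of this shape has a mirror map with rational coefficients. By Theorem~\ref{thm:1}, infinitely many primes occur in its denominators unless it is algebraic or Hilbert modular.

\def\refname{Bibliography}
\end{document}
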